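\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\un}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bL}{\overline L}
\newcommand{\tF}{\widetilde F}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Int}{\operatorname{Int}}

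\begin{document}
\title[Finite ribbon categories and exotic handlebodies]{Finite ribbon categories do not detect exotic four-dimensional handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every unimodular finite ribbon category defines an invariant of four-dimensional $2$-handlebodies up to $2$-deformation. For categories which are neither semisimple nor factorizable, it has been an open question whether this invariant can detect exotic smooth structures, or diffeomorphisms which are not $2$-deformations. We prove that it never does. In every characteristic, for every fundamental group, and with any ribbon graph inserted in the boundary, the invariant is preserved by orientation-preserving homeomorphisms, and even by topological $s$-cobordisms.

The proof uses Barr--Beck reconstruction to separate the algebra of the annulus into a classical part and a non-degenerate part. We also show that the invariants of $2$-complexes defined by unimodular finite symmetric categories depend only on simple homotopy type, and that the closed $4$-manifold invariants of Costantino--Geer--Ha\"ioun--Patureau-Mirand are homeomorphism invariants.
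\end{abstract}

\tableofcontents

\section{Introduction}

This paper answers the question of whether non-semisimple finite ribbon categories can see smooth topology in dimension four. Our approach has a parallel in the computation by Ben-Zvi, Brochier and Jordan \cite{BZBJ} of the factorization homology of a punctured surface. They attach one copy of a single algebra $L$, internal to a braided category, to each handle, and they identify the resulting categories by Barr--Beck monadicity. For a symmetric category their algebras are the rings of functions on representation varieties. We consider this algebra simultaneously for a ribbon category and for its M\"uger centre. The outcome is that a four-dimensional quantum invariant is the integral, over a representation scheme, of a function which is too stable to see smooth structures.

\subsection{Quantum invariants of $2$-handlebodies}

A \emph{$2$-handlebody} is a compact oriented smooth $4$-manifold built from one $0$-handle and finitely many $1$- and $2$-handles. A \emph{$2$-deformation} is a sequence of isotopies, handle slides, and births and deaths of cancelling $1/2$-pairs. Gompf \cite{Go91} conjectured that certain handle decompositions of the $4$-ball cannot be $2$-deformed to the trivial one. This is a four-dimensional counterpart of the Andrews--Curtis problem.

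Bobtcheva and Messia \cite{BM} constructed invariants of $2$-deformation classes from unimodular ribbon Hopf algebras. Beliakova and De Renzi \cite{BDR} extended the construction to an arbitrary unimodular finite ribbon category $\cA$. We denote this invariant by $J_\cA(W)$, or by $J_\cA(W,\Gamma)$ when an $\cA$-coloured ribbon graph $\Gamma$ is placed in $\partial W$. It also underlies the skein-theoretic field theories of \cite{CGHP}.

The limitations known so far come from stabilization. Let $\HH$ be $S^2\times S^2$ minus a ball, presented by the $0$-framed Hopf link. Homeomorphic orientable $4$-manifolds become diffeomorphic after adding copies of $\HH$ \cite{Go84}, so a multiplicative diffeomorphism invariant which is non-zero on $\HH$ cannot separate them. Reutter \cite{Re} used this to rule out semisimple field theories. For factorizable $\cA$ the invariant depends only on the boundary and on classical numerical invariants \cite{BDR}.

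In general, however, $J_\cA(\HH)=0$, and the argument says nothing. Beliakova and De Renzi singled out the Hopf algebras which are neither factorizable nor cosemisimple as having the potential to detect diffeomorphisms which are not $2$-deformations, and examples have been constructed with this aim \cite{FM}. To our knowledge the question has remained open, as has the corresponding question about exotic pairs.

\subsection{Summary of results}

Fix an algebraically closed field of arbitrary characteristic.

\begin{theorem}\label{thm:main}
Let $\cA$ be a unimodular finite ribbon category. Let $W,W'$ be $2$-handlebodies with coloured ribbon graphs $\Gamma,\Gamma'$ in their boundaries. Suppose that $W$ and $W'$ are topologically $s$-cobordant relative to an orientation-preserving diffeomorphism $(\partial W,\Gamma)\cong(\partial W',\Gamma')$. Then
\[
J_\cA(W,\Gamma)=J_\cA(W',\Gamma').
\]
In particular $J_\cA(W)$ depends only on the oriented homeomorphism type of $W$.
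\end{theorem}

In Section \ref{sec:applications} we obtain the following consequences of the theorem and its proof.
\begin{itemize}
\item No invariant $J_\cA$ can prove Gompf's conjecture, distinguish an exotic pair, or detect a cork twist.
\item The invariants of $2$-complexes defined by unimodular finite symmetric categories, a construction going back to Quinn \cite{Qu}, depend only on simple homotopy type. They cannot disprove the Andrews--Curtis conjecture, even in its generalized form.
\item The invariants of closed $4$-manifolds of \cite{CGHP} depend only on the oriented homeomorphism type.
\end{itemize}

\subsection{Detailed overview}

Let $L$ be the annulus algebra of $\cA$, and let $K\subset L$ be the annulus algebra of the M\"uger centre $\cE$. Then $K$ is the algebra of functions on a finite group scheme $\cG$ internal to $\cE$. In Section \ref{sec:BB} we show that the Hopf pairing is non-degenerate on $\bL=L/K^+L$, and that the colour $\Lambda$ of a $2$-handle factors as
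\[
\Lambda=\delta\cdot\kappa .
\]
Here $\delta$ is the delta function at the identity of $\cG$, and $\kappa$ is the integral of $\bL$. The factor $\delta$ imposes the relation given by the $2$-handle on the holonomies around the $1$-handles.

The vanishing of $J_\cA(\HH)$ is caused entirely by $\delta$: a Hopf link imposes the empty relation twice. We therefore stabilize by Hopf links coloured by $\kappa$ alone. These have a non-zero value. They are not coloured by a Kirby colour, but Section \ref{sec:relative} shows that they may be slid freely, provided the product of delta functions is recorded separately. After such a stabilization $W$ and $W'$ have the same Kirby diagram (Section \ref{sec:stable}), and differ only in their products of delta functions. In Section \ref{sec:simple} we prove that this product is a simple homotopy invariant.

Several ingredients have antecedents. The case $\cE=\mathrm{Vect}$ of Proposition \ref{prop:kernel} is due to Shimizu \cite{Sh}. The principle that a braided category is invertible relative to its M\"uger centre appears in the work of Kinnear \cite{Ki}. A reduction of such invariants to contributions from the spine and from the boundary was studied by Bobtcheva and Quinn \cite{BQ}. Step 2 of Proposition \ref{prop:simple} is a form of the commutator criterion of Hog-Angeloni and Metzler \cite{HM}, and Step 1 of Proposition \ref{prop:stable} is a version of the argument of \cite{Go84}.

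\subsection{Outlook}

Finiteness of $\cA$ enters through the existence of integrals and through Lemma \ref{lem:fitting}. We make no claim about categories with infinitely many simple objects, or about derived refinements. Theorem \ref{thm:main} says that a search for exotic phenomena by these methods has to leave the finite abelian setting.

\section{Kirby diagrams and the annulus algebra}\label{sec:background}

This section recalls known material. References are \cite{EGNO} for tensor categories, \cite{Ly,KL,BDR} for the graphical calculus, and \cite{GS} for handle theory. The conventions of \cite{BDR} are dual to ours.

\subsection{The annulus algebra}

Let $\cA$ be a finite ribbon category, with braiding $\sigma$ and twist $\theta$. The coend
\[
L=\int^{X\in\cA}X^*\ot X,\qquad i_X:X^*\ot X\to L,
\]
is the algebra denoted $\mathfrak F_\cA$ in \cite{BZBJ}. It is a Hopf algebra in $\cA$, with structure maps $m,\eta,\Delta,\varepsilon,S$. Every object has a canonical coaction $\rho_X:X\to X\ot L$, natural in $X$. The double braiding defines a Hopf pairing $\omega:L\ot L\to\un$, which satisfies
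\begin{equation}\label{eq:omega}
\omega\circ(S\ot\id)=\omega\circ(\id\ot S),\qquad \omega\circ\sigma_{L,L}^{\pm1}\circ(S\ot S)=\omega .
\end{equation}
The second identity turns a clasp over. Its sign depends on conventions and will not matter.

For a Hopf algebra $H$ in $\cA$ put $H^+=\ker\varepsilon$. We use the following facts \cite{BKLT}.
\begin{enumerate}
\item[(H1)] The largest subobject $\Int H\subset H$ annihilated by $H^+$ on the right is invertible. A non-zero cointegral is non-zero on $\Int H$.
\item[(H2)] The functor $X\mapsto X\ot H$ is an equivalence from $\cA$ to right Hopf modules.
\end{enumerate}
From now on $\cA$ is \emph{unimodular}, that is, $\Int L\cong\un$. There are then a two-sided integral $\Lambda:\un\to L$ with $S\Lambda=\Lambda$, and a two-sided cointegral $\lambda:L\to\un$ with $\lambda\Lambda=1$.

\subsection{Based diagrams}

A Kirby diagram consists of a dotted unlink, a framed link with $n$ components, and possibly a coloured ribbon graph $\Gamma$. We fix a small ball disjoint from the diagram and picture its complement as a half-space. We allow $\Gamma$ to have free ends on the boundary of this half-space, and write $U$ for the tensor product of their colours. All maps of pairs $(\partial W,\Gamma)$ are understood to respect the ball and the ends.

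A \emph{basing} consists of orientations of the framed components, together with disjoint bands, called \emph{legs}, joining them to the boundary. Cutting along the legs gives a tangle $T$ with $n$ arcs. Colour the arcs by arbitrary objects, and insert $(\id\ot\lambda)\circ\rho$ on the strands passing through each dotted circle. The Reshetikhin--Turaev functor and the universal property of $L$ then give an isotopy invariant
\[
[T]:U\ot L^{\ot n}\to\un,
\qquad\text{and}\qquad
J_\cA(W,\Gamma)=[T]\circ(\id_U\ot\Lambda^{\ot n}).
\]
We call the factor $L$ belonging to an arc its \emph{slot}. Operations on tangles correspond to operations on slots as follows.

\begin{enumerate}
\item[(D1)] Doubling an arc, joining two arcs end to end, deleting an arc and reversing an arc precompose $[T]$ with $m$, $\Delta$, $\eta$ and $S^{\pm1}$ respectively. Adding a dotted meridian to an arc precomposes with $(\lambda\ot\id)\Delta=\eta\lambda$.
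\item[(D2)] Any two basings are related by isotopies, reversals of arcs, twists and braidings of legs (which precompose with $\theta_L^{\pm1}$ and $\sigma^{\pm1}$), and \emph{reroutings}. In a rerouting, one leg first runs along a framed arc $\gamma$ in the complement of $T$. Crossing changes between a leg and any other strand are of this form. The value of the rerouted tangle is $[T\cup\gamma]$ precomposed with $\rho_L:L\to L\ot L$ in the slot of that leg, the second factor going to the slot of $\gamma$.
\item[(D3)] For a suitable basing, a handle slide precomposes $[T]$ with $(\id\ot m)(\Delta\ot\id)$, or its inverse, in the two slots concerned. We call this a \emph{straight slide}. A slide of an $X$-coloured strand of $\Gamma$ over a $2$-handle is described in the same way by $(\id\ot m)(\rho_X\ot\id)$.
\end{enumerate}

A $2$-deformation of $(W,\Gamma)$ is realized by isotopies, slides over framed components, births and deaths \cite[\S5.4]{GS}, \cite{BP}. A \emph{birth} adds an arbitrary framed component together with a small dotted meridian of it, and a \emph{death} is the inverse move.

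\begin{lemma}\label{lem:deaths}
If $D$ is $2$-deformed to $D'$, then $D$ can be deformed without deaths to a diagram obtained from $D'$ by births, in such a way that the induced homotopy equivalence is the same.
\end{lemma}

\begin{proof}
Omit each death. The later moves can be performed in the presence of the surviving pair, by using ambient isotopies and by choosing bands which miss the framed component and the small disc bounded by its meridian. At the end the omitted deaths can be performed in their original order, and they produce $D'$.
\end{proof}

\section{Barr--Beck reconstruction over the M\"uger centre}\label{sec:BB}

\subsection{The classical and the non-degenerate part}

Let $\cE\subset\cA$ be the M\"uger centre, that is, the full subcategory of transparent objects. It is a finite symmetric tensor category. The twist is a tensor automorphism of $\id_\cE$, and the ribbon condition gives $\theta^2=\id$ on $\cE$.

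Let $K\subset L$ be the sum of the images of the $i_X$ with $X\in\cE$. It is a central Hopf subalgebra of $L$, and a commutative Hopf algebra in $\cE$. For a commutative algebra $B$ in $\cE$, the algebra maps $K\to B$ therefore form a group $\cG(B)$. The twist defines a central element $z\in\cG(\un)$ with $z^2=1$. The canonical coaction on the object $K$ is the conjugation action of $\cG$.

By \eqref{eq:omega}, the left and right radicals of $\omega$ coincide. Let $p:L\to\bL$ be the quotient by this radical. Then $\bL$ is a Hopf algebra with a non-degenerate pairing $\bar\omega$.

\begin{proposition}\label{prop:kernel}
We have $\ker p=K^+L$.
\end{proposition}

\begin{proof}
Corestriction along $p$ is a tensor functor $P:\cA^L\to\cA^{\bL}$ between the finite tensor categories of right comodules. Every $\bL$-comodule embeds in some $X\ot\bL$, which is a quotient of $P(X\ot L)$. Thus $P$ is surjective, and so preserves projectives \cite[Theorem 6.1.16]{EGNO}. As projectives are injective, every projective of $\cA^{\bL}$ is a summand of the image of a projective. It follows that the right adjoint $P^R=-\,\square_{\bL}L$ is exact and faithful.

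By the Barr--Beck theorem, every $Y\in\cA^{\bL}$ is the coequalizer of $PP^RPP^RY\rightrightarrows PP^RY$. Take $Y=\bL$, so that $P^RY=L$. Put
\[
A=P^R(\un)=\ker\big((p\ot\id)\Delta-\eta\ot\id\big)\subset L .
\]
The projection formula identifies $P^RP(L)$ with $A\ot L$, and the two arrows with $m$ and $\varepsilon\ot\id$. Hence $\ker p=A^+L$.

It remains to see that $A=K$. The pairing $\omega$ is trivial on $K$, so $K\subset A$. Conversely, $A$ is a subobject of $L$ in $\cA^L$, and $p=\eta\varepsilon$ on $A$. The functor $V\bt X\mapsto(V\ot X,\id\ot\rho_X)$ is an equivalence $\cA\bt\cA\to\cA^L$ taking $\int^X X^*\bt X$ to $L$; see \cite{Sh}. Write $\cA$ as the category of comodules over a finite-dimensional coalgebra. Then $\int^X X^*\bt X$ is the regular bicomodule, whose subobjects are the subcoalgebras. Each subcoalgebra is spanned by the matrix coefficients of its comodules. So $A$ is the sum of the images of those $i_X$ which factor through $A$. For such an $X$ we have $p\,i_X=\eta\circ\mathrm{ev}_X$, which says that $X$ is transparent.
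\end{proof}

\subsection{Factoring the integral}

We do not assume that $\cE$ is unimodular. Let $I=\Int K$, an invertible object of $\cE$, and let $\delta:I\to K$ be the inclusion. For $a\in\cG(B)$ put $\delta(a)=a\circ\delta:I\to B$. This morphism is annihilated by the ideal generated by $a(K^+)$, and $a=1$ modulo that ideal. Consequently
\begin{equation}\label{eq:nielsen}
\delta(a)\,\delta(ba^{\pm1})=\delta(a)\,\delta(b)=\delta(a)\,\delta(a^{\pm1}b).
\end{equation}
By Proposition \ref{prop:kernel}, multiplication by $\delta$ induces a morphism $j:I\ot\bL\to L$.

\begin{proposition}\label{prop:integral}
There are an isomorphism $u:I\ot I\to\un$ and a two-sided integral $\kappa:I\to\bL$ such that:
\begin{enumerate}
\item $j\circ(\id\ot\kappa)=\Lambda\circ u$;
\item $\bar\omega\circ(\kappa\ot\kappa)=c\,u$ for a scalar $c\neq0$;
\item $\theta_I=\id$, $\sigma_{I,I}=\id$, $S\delta=\delta$ and $S\kappa=\kappa$.
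\end{enumerate}
\end{proposition}

\begin{proof}
The morphism $j$ is right $L$-linear. It is $\bL$-colinear, because $p$ is trivial on $K$. So $\ker j$ is a Hopf submodule of $I\ot\bL$. This Hopf module is simple by (H2), and $j\ne0$, so $j$ is injective. It therefore maps $I\ot\Int\bL$ isomorphically onto $\Int L\cong\un$.

Since $\bar\omega$ identifies $\bL$ with its dual, pairing with $\Int\bL$ is a non-zero cointegral. By (H1), $\bar\omega$ restricts to an isomorphism $\Int\bL\ot\Int\bL\cong\un$. Hence $\Int\bL\cong I$. Let $\kappa$ be the resulting right integral, and define $u$ by (1). Then (2) holds.

The twist of $K$ is trivial, by dinaturality and $\theta^2=\id$ on $\cE$. So $\theta_I=\id$. Write $\sigma_{I,I}=\tau\id$ and $S\delta=s\delta$. As $K$ is commutative, $s^2=1$. As $K$ is central and $S\Lambda=\Lambda$, injectivity of $j$ gives $S\kappa=s\kappa$. Now \eqref{eq:omega} and (2) give $\tau s^2=1$, so $\tau=1$.

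Finally let $x,y\in\cG(K\ot K)$ be the two tautological points. Apply \eqref{eq:nielsen} along the sequence
\[
(x,y)\to(xy,y)\to(xy,x^{-1})\to(y,x^{-1}).
\]
This gives $\delta(x)\delta(y)=\delta(y)\delta(x^{-1})=s\tau\,\delta(x)\delta(y)$, so $s=1$. In particular $S\kappa=\kappa$, and $\kappa$ is two-sided.
\end{proof}

By (3), permutations act trivially on tensor powers of $I$. We may therefore use $u$ to identify all even powers of $I$ with $\un$, without ambiguity.

The canonical coaction on $I$ is $\id\ot\chi$ for a grouplike element $\chi:\un\to K$. Put $\chi(g)=g\circ\chi$ for $g\in\cG(B)$. This is a character, with $\chi^2=1$ and $\chi(z)=1$. Naturality of the coaction and $S\delta=\delta$ give
\begin{equation}\label{eq:conj}
\delta(gag^{-1})=\chi(g)\,\delta(a),\qquad \delta(a^{-1})=\delta(a).
\end{equation}
If $\cE$ is unimodular then $I=\un$ and $\chi=1$. The reader may wish to assume this on a first reading.

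\section{Representation schemes and simple homotopy}\label{sec:simple}

Let $F$ be a free group of finite rank, and put $\tF=F\times\langle z\rangle$ with $z$ of order two. Let $R$ be the commutative algebra in $\cE$ representing $B\mapsto\Hom(F,\cG(B))$. A basis of $F$ identifies $R$ with a tensor power of $K$, which is the moduli algebra of a punctured disc for the category $\cE$ in the sense of \cite{BZBJ}. Every $w\in\tF$ defines a point $w\in\cG(R)$.

For a tuple $r=(r_1,\dots,r_n)$ in $\tF$, let $\fa(r)\subset R$ be the ideal generated by the $r_i(K^+)$, and put
\[
\delta(r)=\delta(r_1)\cdots\delta(r_n):I^{\ot n}\to R .
\]
The algebra $R/\fa(r)$ is the universal quotient in which all $r_i$ are trivial. So $\fa(r)$ depends only on the normal closure of $r$, and it annihilates $\delta(r)$.

Let $X(r)$ be the presentation complex of the image of $r$ in $F$, and let $\pi$ be its fundamental group. Modulo $\fa(r)$, the element $\chi(g)$ depends only on the class of $g$ in $H_1(\pi;\ZZ/2)$.

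\begin{lemma}\label{lem:fitting}
Let $\fa$ be an ideal of a commutative algebra $B$ in $\cE$, and let $\fa^\infty$ be the eventual value of its powers. Then $B=\fa^\infty\oplus B_0$ for an ideal $B_0$. In particular no non-zero subobject of $\fa^\infty$ is annihilated by $\fa$.
\end{lemma}

\begin{proof}
By the main theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ}, an algebra in a finite tensor category has a greatest nilpotent ideal $\mathfrak n$, and the quotient by it is a finite product of simple algebras. Let $\fb\subset B$ be the preimage of the product of those factors of $B/\mathfrak n$ in which $\fa$ maps to zero. Then $\fa+\fb=B$ and $\fa\fb\subset\mathfrak n$. For large $N$ we get $\fa^N+\fb^N=B$ and $\fa^N\fb^N=0$, so $B=\fa^N\oplus\fb^N$. A subobject of $\fa^N$ annihilated by $\fa$ is annihilated by both summands, and so is zero.
\end{proof}

\begin{proposition}\label{prop:simple}
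Let $r,r'$ be $n$-tuples with the same normal closure $\widetilde N\subset\tF$. Let $f:X(r)\to X(r')$ be a cellular homotopy equivalence which is the identity on $1$-skeleta, and let $M\in GL_n(\ZZ\pi)$ be its matrix on the $2$-chains of the universal covers. If $[M]=[\pm g]$ in $K_1(\ZZ\pi)$ for some $g\in\pi$, then
\[
\delta(r')=\chi(g)\,\delta(r).
\]
\end{proposition}

\begin{proof}
Put $\fa=\fa(r)=\fa(r')$. Suppose first that $z\in\widetilde N$ and that $z\neq1$ in $\cG(\un)$. Then $z(K^+)=\un$, since $\un$ is simple. So $\fa=R$, and both sides vanish. We exclude this case from now on. In all other cases, two elements of $\widetilde N$ with the same image in $F$ define the same point of $\cG(R)$.

\emph{Step 1: reduction to $M=1$.} Adjoining a new generator to $F$ and to both tuples tensors both sides with $\delta$, which is harmless. After doing so several times, $M$ is a product of elementary matrices and of $\mathrm{diag}(\pm g,1,\dots,1)$. Elementary row operations are realized by moves $r_i\mapsto r_i(hr_jh^{-1})^{\pm1}$ with $j\ne i$. These do not change $\delta(r)$, since $hr_jh^{-1}=1$ modulo the annihilator of $\delta(r_j)$. The diagonal matrix is removed by conjugating and possibly inverting $r_1$, which multiplies $\delta(r)$ by $\chi(g)$, by \eqref{eq:conj}. So we may assume $M=1$, and must prove $\delta(r)=\delta(r')$.

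\emph{Step 2: commutators.} The image under $f$ of the $i$th cell of $X(r)$ gives an expression in $F$,
\[
r_i=\prod_k\big(g_k\,r'_{j_k}\,g_k^{-1}\big)^{\epsilon_k},
\qquad\text{with}\qquad
\sum_{k:\,j_k=j}\epsilon_k\,g_k=M_{ij}\ \text{ in }\ZZ\pi .
\]
Let $Y$ be the normal closure of new generators $y_1,\dots,y_n$ in $F*\langle y_1,\dots,y_n\rangle$. Choose representatives in $F$ for the elements of $\pi$, representing $1$ by $1$. Each $g_k$ is its representative times an element of $Y$ evaluated at $y=r'$. Substituting, we obtain words $w_i\in Y$ with $r_i=w_i|_{y=r'}$. Conjugation by $Y$ is trivial on $Y/[Y,Y]$, and $M=1$, so
\[
w_i\in y_i[Y,Y].
\]
By the first paragraph, $r_i=w_i|_{y=r'}$ also holds in $\cG(R)$.

\emph{Step 3: commutators fix the delta function.} Put $\fm=K^+$, and write $K=\fm^\infty\oplus K_0$ as in Lemma \ref{lem:fitting}. Let $e\ge0$ be maximal with $\fm^eK_0\neq0$. This subobject is annihilated by $\fm$, so it is the simple object $\Int K$. Hence $\delta$ factors through $\fm^e$, and $\fm^{e+1}=\fm^\infty$.

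Let $B=R\ot K^{\ot n}$, with tautological points $y_1,\dots,y_n$, and let $\fb$ be the ideal generated by the $y_i(\fm)$. Then $\delta(y)=\prod_i\delta(y_i)$ factors through $\fb^{ne}$. Also $\fb^{ne+1}=\fb^\infty$, since any product of $ne+1$ of the ideals $y_i(\fm)B$ involves one of them at least $e+1$ times.

Let $\Phi$ be the $R$-algebra endomorphism of $B$ given by $y_i\mapsto w_i$. The kernel of $\cG(B/\fb^2)\to\cG(B/\fb)$ is a group of derivations, so it is abelian. It is normal and contains the $y_i$, so it contains the image of $Y$. Thus $w_i=y_i$ in $\cG(B/\fb^2)$. This means that $\Phi$ is the identity modulo $\fb^2$, and hence on every $\fb^k/\fb^{k+1}$. Therefore $\delta(w)-\delta(y)$ factors through $\fb^\infty$.

Now apply the map $B\to R$ given by $y=r'$, which takes $\fb$ to $\fa$. We find that $\delta(r)-\delta(r')$ factors through $\fa^\infty$. It is also annihilated by $\fa$, so it vanishes by Lemma \ref{lem:fitting}.
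\end{proof}

\section{The invariant relative to the centre}\label{sec:relative}

Let $T$ be a based diagram with $n$ framed components. Let $F$ be the fundamental group of the complement of its dotted circles, and define $\tF$ and $R$ as above. A framed arc with its ends on the boundary of the half-space has a \emph{class} in $\tF$, given by its homotopy class and by the parity of the framing of its closure. Let $t=(t_1,\dots,t_n)$ be the classes of the arcs of $T$. The complex $X(t)$ is a spine of the handlebody.

Add to $T$ evenly framed arcs representing a basis of $F$, and restrict their slots to $K$. This gives a morphism
\[
\Theta_T:U\ot R\ot L^{\ot n}\to\un .
\]
We write formulas for it with generalized elements. No ambiguity arises from moving factors of $K$ or $R$, as these are transparent.

\begin{lemma}\label{lem:balance}
Adding a further arc of class $w\in\tF$, with $a\in K$ in its slot, has the effect of multiplying the argument in $R$ by $w(a)$. In particular $\Theta_T$ does not depend on the chosen arcs, and
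\begin{equation}\label{eq:balance}
\Theta_T(\nu\ot\cdots\ot a\ell_i\ot\cdots)=\Theta_T(\nu\,t_i(a)\ot\cdots\ot\ell_i\ot\cdots)
\qquad(a\in K).
\end{equation}
\end{lemma}

\begin{proof}
A transparent strand passes through all undotted strands, including itself, and $\theta^2=\id$ on it. So its contribution depends only on its class in $\tF$. We may thus replace it by a concatenation of parallel copies of the basis arcs and their reverses, with at most one curl. By (D1), this applies an iterated coproduct to $a$, followed by antipodes, possibly $z$, and multiplication in $R$. That composite is the algebra map $w:K\to R$. For \eqref{eq:balance}, note that by (D1) multiplication by $a$ in the $i$th slot adds a parallel copy of the $i$th arc, and this has class $t_i$.
\end{proof}

\begin{definition}
A morphism $\nu:I^{\ot n}\to R$ is \emph{admissible} for $T$ if it is annihilated by $\fa(t)$. In that case \eqref{eq:balance} shows that $\Theta_T(\nu\ot-)$ vanishes on $K^+L$ in each slot. By Proposition \ref{prop:kernel} it descends to $\bL^{\ot n}$. We insert $\kappa$ in every slot, identify $I^{\ot2n}$ with $\un$, and denote the result by
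\[
\langle T,\nu\rangle\in\Hom(U,\un).
\]
\end{definition}

\begin{proposition}\label{prop:moves}
Let $\nu$ be admissible for $T$.
\begin{enumerate}
\item We have $\langle T,\delta(t)\rangle=J_\cA(W,\Gamma)$.
\item Adding a split $0$-framed Hopf link, with its standard basing, multiplies $\langle T,\nu\rangle$ by $c$.
\item If $T^+$ is obtained by a birth whose new component has class $t_0$, then $\langle T^+,\nu\,\delta(t_0)\rangle=\langle T,\nu\rangle$.
\item If $T'$ is obtained by rerouting a leg along an arc of class $g$, then $\langle T',\chi(g)\nu\rangle=\langle T,\nu\rangle$.
\item The value $\langle T,\nu\rangle$ is unchanged by isotopies, reversals, twists and braidings of legs, and straight slides of framed components or of $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The moves in (2), (4) and (5) preserve the normal closure of $t$, and hence admissibility. In (3) we use the inclusion of $F$ into the free group of $T^+$, and $\nu\,\delta(t_0)$ is clearly admissible.

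By \eqref{eq:balance}, a factor $\delta(t_i)$ may be moved into the $i$th slot, where it combines with $\kappa$ to give $\Lambda$ by Proposition \ref{prop:integral}(1). Doing this in every slot proves (1). Doing it in the new slot of $T^+$ leaves a component coloured by $\Lambda$ with a dotted meridian. By (D1) this can be erased, at the cost of $\lambda\Lambda=1$. This proves (3). Part (2) is Proposition \ref{prop:integral}(2).

For (4), regard the arc $\gamma$ of (D2) as part of the graph. Then $\Theta_{T\cup\gamma}(\nu\ot-)$ still descends to $\bL$ in the $n$ original slots. Naturality of the canonical coaction gives
\[
(p\ot\id)\circ\rho_L=\rho_{\bL}\circ p,\qquad \rho_{\bL}\circ\kappa=\kappa\ot\chi .
\]
So $\gamma$ receives $\chi\in K$, and it contributes $\chi(g)$ by Lemma \ref{lem:balance}. Since $\chi^2=1$, we obtain (4).

In (5), isotopy invariance is inherited from that of $[\,\cdot\,]$. The other operations descend to $\bL$, because $p$ is a morphism of Hopf algebras. Reversals, twists and braidings then fix $\kappa^{\ot n}$ by Proposition \ref{prop:integral}(3). The maps of (D3) act trivially because $\kappa$ is a two-sided integral of $\bL$.
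\end{proof}

Part (2) is the point of the construction. The Hopf link is added without any change in $\nu$, and so contributes $c\neq0$ in place of $J_\cA(\HH)$.

\section{Stabilization}\label{sec:stable}

The boundary sum $W\natural k\HH$ is homotopy equivalent to the wedge of $W$ with $2k$ two-spheres. Let $q:W\natural k\HH\to W$ be the map collapsing these spheres. The kernel of $q$ on $\pi_2$ is $(\ZZ\pi)^{2k}$, with the standard hyperbolic intersection form. Define $q'$ likewise for $W'$.

\begin{proposition}\label{prop:stable}
Let $Z$ be an $s$-cobordism as in Theorem \ref{thm:main}, and let $h:W\to W'$ be the simple homotopy equivalence which it induces. For some $k$ there is a $2$-deformation
\[
\varphi:(W\natural k\HH,\Gamma)\longrightarrow(W'\natural k\HH,\Gamma')
\qquad\text{with}\qquad q'\varphi\simeq hq .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a diffeomorphism.} The smooth structure on $\partial Z$ extends over $Z$ if and only if the Kirby--Siebenmann class in $H^4(Z,\partial Z;\ZZ/2)\cong H_1(Z;\ZZ/2)$ vanishes \cite{KS}. Represent this class by a circle in a collar of $W$. Replace a neighbourhood $S^1\times D^4$ of it by $S^1\times E$, where $E$ is Freedman's $E_8$-manifold \cite{Fr} with an open ball removed. Call the result $V$.

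Collapsing $E$ to $D^4$ gives a map $V\to Z$ which is an isomorphism on $\pi_1$. The stable tangent bundle of $V$ is the pullback of that of $Z$, plus the pullback of a bundle over $S^4$ with non-zero Kirby--Siebenmann class. The two obstructions cancel, so $V$ is smoothable relative to its boundary. Composing with a retraction of $Z$ gives a map $Q:V\to W'$. It restricts to $h$ on $W$ and to the identity on $W'$, and it satisfies $Q^*w_2(W')=w_2(V)$.

Both ends of $V$ include by isomorphisms on $\pi_1$. By handle trading \cite{Wa}, $V$ is built from $W$ using only $2$- and $3$-handles. The attaching circle of each $2$-handle is null-homotopic in $W$. As $h$ is a homotopy equivalence, we can choose the null-homotopy so that, together with the core of the handle, it forms a sphere killed by $Q$. Isotope the circles along these null-homotopies into small balls. Since $w_2(V)$ vanishes on the spheres, the framings are untwisted. The middle level of $V$ is therefore $W\natural k\HH$. The belt spheres are null-homotopic in $V$, so $Q$ restricts to $hq$ on this level.

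The same argument applies from the other end, and the Euler characteristic shows that it gives the same $k$. We obtain a diffeomorphism
\[
f:X=W\natural k\HH\longrightarrow X'=W'\natural k\HH
\]
which extends the given boundary map and satisfies $q'f\simeq hq$.

\emph{Step 2: replacing $3$-handles by $2$-handles.} Identify $X$ with $X'$ by $f$. By Cerf's theorem the two handle decompositions are joined by isotopies, slides, births and deaths. As $X$ and $\partial X$ are connected and non-empty, no further $0$- or $4$-handles are needed \cite{Ce}, \cite[\S4.2]{GS}. The birth of a $2/3$-pair adds a split $0$-framed unknot. We may therefore perform all such births at the beginning, and all such deaths at the end.

At each intermediate stage let $N\subset X$ be the union of the handles of index at most two, and let $S_1,\dots,S_l\subset\partial N$ be the attaching spheres of the $3$-handles. At the start $N$ is presented by the diagram of $X$ and a split $0$-framed unlink $U_1,\dots,U_l$. The sphere $S_i$ is a spanning disc of $U_i$, capped off. Let $\mu_i$ be a $0$-framed meridian of $U_i$, and let $N^+$ be obtained by attaching $2$-handles to $N$ along the $\mu_i$. Then $N^+=X\natural l\HH$, and its collapse map $C:N^+\to X$ extends the inclusion of $N$.

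Carry the $\mu_i$, the graph and the map $C$ through the moves. We maintain the conditions that $\mu_i$ meets $S_i$ once and misses the other spheres, and that the graph misses all the $\mu_i$ and $S_i$. Moves of handles of index at most two preserve these conditions. When $S_i$ slides over $S_j$, the new sphere meets $\mu_j$ once, and we remove this intersection by sliding $\mu_j$ over $\mu_i$. In this way $N^+$ undergoes a $2$-deformation, throughout which its boundary stays identified with $\partial X$.

At the end, $N^+$ is presented by the diagram of $X'$, the curves $\mu_i$, and $0$-framed meridians $U'_i$ of the $\mu_i$ which link nothing else. The map $C$ is homotopic to the identity on $X'$, and it kills the spheres represented by the $U_i'$.

\emph{Step 3: splitting off the Hopf links.} The restriction of $C$ to the core of the handle $\mu_i$ is a null-homotopy of $\mu_i$ in $X'$. It expresses the class of $\mu_i$ as a product of conjugates of the attaching words of $X'$ and their inverses. Slide $\mu_i$ over the $2$-handles of $X'$ accordingly. Then $\mu_i$ becomes null-homotopic in the complement of the dotted circles, and the sphere which it represents is killed by $C$.

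By sliding over $U_i'$ we can change any crossing of $\mu_i$ with an undotted strand, and we can change its framing by any even integer. These slides alter the $2$-cells only by spheres killed by $C$. We may thus turn each $\mu_i\cup U'_i$ into a split Hopf link. The framing of $\mu_i$ is even, because the intersection form on the kernel of $C$ is hyperbolic, so we can make it zero.

We have reached the standard diagram of $X'\natural l\HH$, and $C$ has become its collapse map. The graph is isotopic to $\Gamma'$ in the boundary, and such an isotopy is realized by isotopies of the diagram and slides of the graph. This proves the proposition, with $k+l$ in place of $k$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k$ and $\varphi$ as in Proposition \ref{prop:stable}. By Lemma \ref{lem:deaths}, the diagram of $W\natural k\HH$ can be deformed without deaths to a diagram $\widetilde T$ which is obtained from that of $W'\natural k\HH$ by births. Base the diagram of $W'\natural k\HH$ so that its Hopf links are standard, and extend this basing to $\widetilde T$. The arcs of $\widetilde T$ then have classes $(r',1,\dots,1)$. Here $r'$ lists the classes of the components of $W'$ and of the components added by births, and the $2k$ trivial entries come from the Hopf links. By parts (1)--(3) of Proposition \ref{prop:moves},
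\begin{equation}\label{eq:right}
\langle\widetilde T,\delta(r')\rangle=c^kJ_\cA(W',\Gamma').
\end{equation}

\emph{Following the deformation.} Now start from a based diagram of $W$, add $k$ standard Hopf links, and follow the deformation to $\widetilde T$, changing the basing whenever necessary. Along the way we keep a tuple $r$. It begins as the list of classes of the components of $W$. It is transported by isotopies, and at each birth the class of the new component is appended to it. \emph{Slides and changes of basing do not alter $r$.} At every stage $r$ has the same normal closure as the current tuple $t$, and we have a homotopy equivalence
\[
X(r)\vee\bigvee_{2k}S^2\longrightarrow X(t)
\]
which is the identity on $1$-skeleta.

Let $M_1$ be the matrix of this equivalence on $2$-chains. A straight slide multiplies $M_1$ by an elementary matrix. A reversal or braiding multiplies it by a signed permutation matrix, and a birth adds an identity block. A rerouting along $g$ multiplies it by a diagonal matrix with one entry $g^{\pm1}$ and the others $1$. Thus at the end $[M_1]=[\pm g_1]$ in $K_1(\ZZ\pi)$, where the class of $g_1$ in $H_1(\pi;\ZZ/2)$ is the sum of the classes of all the reroutings. Proposition \ref{prop:moves} gives
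\begin{equation}\label{eq:left}
\langle\widetilde T,\chi(g_1)\,\delta(r)\rangle=c^kJ_\cA(W,\Gamma).
\end{equation}

\emph{Comparing the delta functions.} The complexes $X(r)$ and $X(r')$ are obtained from spines of $W$ and $W'$ by elementary expansions. The final equivalence
\[
X(r)\vee\bigvee_{2k}S^2\longrightarrow X(r')\vee\bigvee_{2k}S^2
\]
represents $\varphi$. Since $q'\varphi\simeq hq$, the matrix $M_1$ is block triangular. One diagonal block $M$ is the matrix of a map $X(r)\to X(r')$ which is the identity on $1$-skeleta and represents $h$. The other diagonal block $A$ describes $\varphi$ on the kernels of $q$ and $q'$.

Since $h$ is simple, $[M]=[\pm g_0]$ for some $g_0\in\pi$. By Proposition \ref{prop:simple},
\begin{equation}\label{eq:middle}
\delta(r')=\chi(g_0)\,\delta(r).
\end{equation}

\emph{The sign.} If $\chi=1$ there is nothing more to check. In general we claim that $g_0$ and $g_1$ agree in $H_1(\pi;\ZZ/2)$. We have $[A]=[\pm g_1g_0^{-1}]$. Since $\varphi$ is induced by an orientation-preserving diffeomorphism, $A$ is an isometry of the hyperbolic form over $\ZZ\pi$.

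Let $a:\pi\to\{\pm1\}$ be a homomorphism. Applying $a$, and the trivial homomorphism, to the entries of $A$ gives two isometries $A_a$ and $A_1$ of the integral hyperbolic lattice. They are congruent modulo $2$. An isometry of this lattice has determinant $(-1)^d$, where $d$ is the Dickson invariant of its reduction modulo $2$ \cite[Chapter IV, \S5]{Kn}. Hence
\[
a(g_1g_0^{-1})=\det A_a/\det A_1=1,
\]
which proves the claim.

It follows that $\chi(g_1)\delta(r)=\chi(g_0)\delta(r)$. Equations \eqref{eq:right}, \eqref{eq:left} and \eqref{eq:middle} now give $c^kJ_\cA(W,\Gamma)=c^kJ_\cA(W',\Gamma')$, and $c\neq0$.

Finally, a homeomorphism $W\to W'$ can be isotoped to be a diffeomorphism on the boundary. Its mapping cylinder is then an $s$-cobordism, by the topological invariance of Whitehead torsion \cite{Ch}. This gives the last assertion.
\end{proof}

\section{Examples and applications}\label{sec:applications}

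\begin{example}
Let $\cA$ be a unimodular finite symmetric category with its canonical ribbon structure. Then $K=L$ and $\bL=\un$, so $c\neq 0$ is just a normalization. On the other hand $J_\cA(\HH)=\varepsilon(\Lambda)^2$. This vanishes for the representations of a non-reduced unimodular finite group scheme, and for those of a unimodular finite supergroup with non-zero odd part. In these cases ordinary stabilization gives no information, and the content of Theorem \ref{thm:main} lies in Proposition \ref{prop:simple}.
\end{example}

\subsection{Handle decompositions and corks}

\begin{corollary}
Every $2$-handlebody homeomorphic to the $4$-ball has $J_\cA=1$. If $W$ is contractible, then $J_\cA(W,\Gamma)$ depends only on the oriented diffeomorphism type of $(\partial W,\Gamma)$.
\end{corollary}

\begin{proof}
The first statement is immediate. For the second, an orientation-preserving diffeomorphism between the boundaries of compact contractible $4$-manifolds extends to a homeomorphism \cite{Fr}.
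\end{proof}

\begin{remark}
The graph $\Gamma$ may consist of arcs with arbitrary colours. So Theorem \ref{thm:main} also applies to the morphisms $L^{\ot s}\to\un$ which the functor of \cite{BDR} assigns to Kirby tangles having all their ends on one side.
\end{remark}

\subsection{Invariants of $2$-complexes}

For $\cA$ as in the example above we have $I=\un$ and $z=1$. By Lemma \ref{lem:balance}, the invariant of a handlebody with $d$ one-handles and spine $X(r)$ is $\lambda^{\ot d}\circ\delta(r)$. It is thus an invariant of presentations up to Andrews--Curtis moves and stabilization.

\begin{corollary}
This invariant depends only on the simple homotopy type of $X(r)$.
\end{corollary}

\begin{proof}
Suppose we are given a simple homotopy equivalence between two presentation complexes. Adjoin to each presentation the generators of the other, with relators expressing them in the old generators by means of the induced isomorphism of groups. This does not change the invariants. The two presentations now have the same generators and the same normal closure, and the equivalence is homotopic to one which is the identity on $1$-skeleta. They have equally many relators, by the Euler characteristic. Proposition \ref{prop:simple} applies, with $\chi=1$.
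\end{proof}

\subsection{Closed manifolds}

Following \cite{CGHP}, call $\cA$ \emph{chromatic non-degenerate} if encircling the projective cover of $\un$ by a $0$-framed $\Lambda$-coloured unknot gives a non-zero endomorphism. For such categories, \cite{CGHP} constructs a diffeomorphism invariant of closed connected oriented $4$-manifolds. Normalized to be $1$ on $S^4$, it is multiplicative under connected sum, and its value on $S^2\times S^2$ is $J_\cA(\HH)$ up to a non-zero factor.

\begin{corollary}
This invariant depends only on the oriented homeomorphism type.
\end{corollary}

\begin{proof}
Chromatic non-degeneracy implies that $\Lambda$ does not lie in the radical of $\omega$. So $p\Lambda$ is a non-zero integral of $\bL$, and is therefore a non-zero multiple of $\kappa$. By Proposition \ref{prop:integral}(2),
\[
J_\cA(\HH)=\bar\omega(p\Lambda\ot p\Lambda)\neq0 .
\]
Homeomorphic closed oriented smooth $4$-manifolds become diffeomorphic after connected sum with sufficiently many copies of $S^2\times S^2$ \cite{Go84}, and this factor can now be cancelled.
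\end{proof}

\end{document}
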